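\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[boxed,linesnumbered,vlined]{algorithm2e}
\usepackage{palatino,amssymb,amsmath,amsthm,hyperref}

\newtheorem{claim}{Claim}[section]
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{definition}[claim]{Definition}
\newtheorem{corollary}[claim]{Corollary}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\ER}{\mathcal{G}}
\newcommand{\slots}{\mathcal{E}}
\newcommand{\chain}{\mathcal{A}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\ee}{\mathsf{e}}

\begin{document}
\title{Predicting Clique Counts is as Hard as Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Counting $k$-cliques in an Erd\H{o}s--R\'enyi graph is known to be as hard as in the worst case, provided that the average-case algorithm almost never errs. Boix-Adser\`a, Brennan and Bresler asked whether this persists at error rates such as $1/4$. Goldreich asked whether, for the parity of the count, any success rate above $1/2$ is enough. We show that the answer to both questions is yes. Fix $k$, and let $f$ be an oracle on $n$-vertex graphs.
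\begin{enumerate}
\item If $f$ gives the parity of the number of $k$-cliques for a $\frac12+\eps$ fraction of graphs, then the parity can be computed for every $n$-vertex graph with $\poly(1/\eps)$ queries, in time $n^2\cdot\poly(1/\eps)$.
\item If $f$ gives the exact number for an $\eps$ fraction of graphs, then the exact number can be computed for every $n$-vertex graph in time $n^2\cdot\poly(\log n,1/\eps)$.
\end{enumerate}
Earlier reductions needed success rates $1-2^{-\Theta(k^2)}$ and $1-1/\poly(\log n)$, respectively. Ours are uniform and non-adaptive, and they extend to all prime moduli, all edge densities, and hypergraphs.

Under the non-uniform exponential time hypothesis we also determine the exponents up to constant factors. There is an absolute constant $\alpha>0$ such that, for large $k$, circuits of size $n^{\alpha k}$ count the $k$-cliques of a random graph correctly with probability $O(n^{-\alpha k})$.

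One step of our reduction borrows an idea from the coordinate oracles that De, Mossel and Neeman built for tolerant junta testing.
\end{abstract}

\section{Introduction}

Counting cliques is one of the central problems of fine-grained complexity. For a constant $k\ge3$ and a graph $G$, let $\Cl(G)$ be the number of $k$-cliques of $G$. Exhaustive search finds $\Cl(G)$ in time $O(n^k)$, and under the exponential time hypothesis (ETH) the exponent has to grow linearly with $k$~\cite{CHKX}. This paper concerns the case where $G$ is drawn from $\ER(n,c)$, in which each edge is present independently with probability $c$.

A \emph{worst-case to average-case reduction} for this problem is a randomized algorithm that receives an arbitrary $n$-vertex graph $G^*$, along with an oracle $f$ that agrees with $\Cl$ on part of $\ER(n,c)$. It must output $\Cl(G^*)$ with probability at least $2/3$. Such a reduction is judged by
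\begin{enumerate}
\item its running time, which ideally is close to the input length $n^2$; and
\item the error rate of $f$ that it tolerates, when the errors are placed adversarially.
\end{enumerate}

Goldreich and Rothblum~\cite{GR} gave an $\tilde O(n^2)$-time reduction that works even when $f$ is rarely correct, but for a specially constructed distribution on graphs. Boix-Adser\`a, Brennan and Bresler~\cite{BBB} obtained a reduction to $\ER(n,c)$ itself, and to its hypergraph analogue. For constant $k$ and $c$, their reduction for exact counting tolerates an error rate of $1/\poly(\log n)$. They left open whether hardness holds at a constant error rate such as $1/4$, even for $\ER(n,1/2)$.

\paragraph*{Weak predictors.} The most demanding form of the question allows $f$ to be barely better than a random guess.

\begin{definition}
Let $p$ be a prime. A function $f$ with values in $\F_p$ has \emph{advantage} $\eps$ on $\ER(n,c)$ if
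\[
\Pr_{G\sim\ER(n,c)}[f(G)\equiv\Cl(G) \pmod p]\ge\frac1p+\eps .
\]
\end{definition}

For $p=2$ and $c=1/2$, a small constant error rate can be tolerated. This was shown in~\cite{BBB}, and Goldreich~\cite{Gol} gave a simpler reduction with the following parameters.

\begin{theorem}[\cite{BBB,Gol}]\label{thm:old}
For every $k\ge3$, there is an $O(n^2)$-time reduction that computes $\Cl(G^*)\bmod2$ from any oracle that errs on at most a $2^{-\Theta(k^2)}$ fraction of $n$-vertex graphs.
\end{theorem}

Goldreich asked whether an $\tilde O(n^2)$-time reduction exists for every constant advantage $\eps>0$. The difficulty is that $\Cl\bmod2$ is a polynomial of degree $\binom k2$, and Theorem~\ref{thm:old} treats it as a Reed--Muller codeword. Once the error rate reaches $2^{-\binom k2}$, the number of nearby codewords can grow with $n$, so even list decoding is unavailable.

There has been progress in special cases. For triangles, Hirahara and Shimizu~\cite{HS22,HS23} proved hardness amplification theorems by non-uniform reductions, in particular for the parity of the number of triangles in a random tripartite graph. Nareddy and Mishra~\cite{NM} handled every constant advantage when the set of graphs on which $f$ errs is chosen at random. To our knowledge, both questions have remained open for adversarial errors.

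Our main result settles them, in the generality of~\cite{BBB}. Fix $k>s\ge2$. From now on, $\ER(n,c)$ is the random $s$-uniform hypergraph, and a $k$-clique is a $k$-set all of whose $s$-subsets are edges. Graphs are the case $s=2$. Write $\bar c=\min(c,1-c)$.

\begin{theorem}\label{thm:main}
There are a constant $C=C(k)$ and a randomized algorithm \textsf{Count-from-predictor} with the following properties. Its inputs are a prime $p$, numbers $c,\eps\in(0,1)$, a hypergraph $G^*$ on $[n]$, and an oracle $f$ that maps hypergraphs on $[n]$ to $\F_p$. It outputs an element of $\F_p$ or the symbol $\bot$.
\begin{enumerate}
\item If $f$ has advantage $\eps$ on $\ER(n,c)$, the output is $\Cl(G^*)\bmod p$ with probability at least $9/10$.
\item For every $f$, the output is an incorrect element of $\F_p$ with probability at most $1/10$.
\end{enumerate}
The algorithm makes at most $Q=(p/(\eps\bar c))^C$ non-adaptive queries and runs in time $O(Qn^s)$.
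\end{theorem}

Taking $s=p=2$ and $c=1/2$ answers Goldreich's question, with $O(n^2)$ time and a constant number of queries. Both failure probabilities drop to any $\beta>0$ if we make $O(\log(1/\beta))$ runs and output the majority value, or $\bot$ if there is none. Since the cost is polynomial in $p$, the theorem also answers the question of~\cite{BBB}.

\begin{corollary}\label{cor:exact}
Suppose that $\Pr_{G\sim\ER(n,c)}[f(G)=\Cl(G)]\ge\eps$. Then for every $G^*$ on $[n]$, the integer $\Cl(G^*)$ can be computed with probability $2/3$ using $\poly(\log n,1/\eps,1/\bar c)$ queries to $f$ and time $n^s\cdot\poly(\log n,1/\eps,1/\bar c)$.
\end{corollary}

\begin{proof}
For every prime $p\ge2/\eps$, the function $f\bmod p$ has advantage $\eps/2$. Take the first $\lceil k\log_2n\rceil$ such primes. They are bounded by $\poly(\log n,1/\eps)$, and their product exceeds $\Cl(G^*)$. Apply Theorem~\ref{thm:main} to each, with failure probability $1/(3\lceil k\log_2n\rceil)$, and use the Chinese remainder theorem.
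\end{proof}

Randomized predictors are covered as well. If one has advantage $\eps$, then at least an $\eps/2$ fraction of its coin sequences give advantage $\eps/2$. We can try $O(1/\eps)$ sequences, and by Item~2 (amplified) the bad ones do no harm. Thus, for fixed $p$ and $c$, obtaining advantage $n^{-o(1)}$ requires the same time exponent as solving the worst case, whenever the latter exponent exceeds $s$.

Our constant $C(k)$ is exponential in $k$, so Theorem~\ref{thm:main} says nothing useful about advantage $n^{-\Omega(k)}$. We can reach that regime at the price of a non-uniform assumption. By \emph{non-uniform ETH} we mean the following version of the hypothesis of~\cite{IPZ}: for some $\lambda>0$ and all large $N$, no circuit of size $2^{\lambda N}$ decides satisfiability of 3-CNF formulas with $N$ clauses.

\begin{theorem}\label{thm:eth}
Assume non-uniform ETH, and let $s=2$. There are constants $\alpha>0$ and $k_0$ such that the following holds for all $k\ge k_0$ and all sufficiently large $n$. For every integer $2\le q\le n^k$ and every circuit $f$ of size $n^{\alpha k}$ with outputs in $\{0,\dots,q-1\}$,
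\[
\Pr_{G\sim\ER(n,1/2)}[f(G)\equiv\Cl(G)\pmod q]\le\frac1q+n^{-\alpha k}.
\]
\end{theorem}

With $q=n^k$, such circuits find the exact count with probability at most $2n^{-\alpha k}$. In that statement both exponents are optimal up to the value of $\alpha$: exhaustive search has size $n^{k+o(1)}$, and the best constant guess succeeds with probability at least $n^{-k}$.

\subsection{Overview of techniques}

Our plan parallels the tolerant junta tester of De, Mossel and Neeman~\cite{DMN}. They face a function that may be only weakly correlated with anything structured, and yet they extract accurate oracles for its influential coordinates. They do so in three moves. A random restriction turns the coordinate into a linear term. A randomized Fourier operator then suppresses all competing terms, which succeeds with inverse-polynomial probability. Finally, a test that needs no noise tolerance discards the failed attempts. We make three similar moves, with blocks of vertices as the coordinates, and the second borrows their idea of isolation by a Fourier operator.

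\subsubsection{Sketch of \textsf{Count-from-predictor}.}
\begin{enumerate}
\item Divide the vertices into $t$ blocks and randomly fix all edges that are not inside a block. The count is not yet a sum over blocks, because most cliques meet several of them. An alternating sum over $2^{k-s+1}$ partial resamplings cancels all such cliques. By Cauchy--Schwarz, the same alternating sum of values of $f$ still has an advantage. This use of Cauchy--Schwarz goes back to Babai, Nisan and Szegedy~\cite{BNS}. Kolaitis and Kopparty~\cite{KK} used an argument of this kind to show that subgraph counts are equidistributed modulo $p$.

\item We now have a weak predictor for $\tau(W_1)+\dots+\tau(W_t)$, where $W_j$ describes block $j$ and $\tau$ is a signed clique count. We put our input in a random block, let $\ell$ bits control all the other blocks, and take a random Fourier coefficient in those bits. With probability $2^{-O(\ell)}$, its phase reveals $\tau$ on almost every input, and $\ell$ need only be logarithmic. Guessing logarithmically many values in this way is familiar from the Goldreich--Levin theorem~\cite{GL}. For $p=2$, the uniform XOR lemma of Impagliazzo, Jaiswal, Kabanets and Wigderson~\cite{IJKW} gives a similar conclusion with far fewer blocks. Our operator has a short analysis and costs only $\poly(p)$, as Corollary~\ref{cor:exact} requires.

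\item Multilinearity converts an accurate oracle for $\tau$ into a procedure that works on every input, as in~\cite{BBB,Gol}. We use an exact coupling here, which avoids factors of $\log n$.

\item Most attempts at Step~2 fail, and we have no solved random instances with which to recognize a success. We use a self-test in the style of Blum, Luby and Rubinfeld~\cite{BLR}. It rests on the fact that cliques are easy to count when the edge weights have rank one.
\end{enumerate}

\subsubsection{Sketch of the proof of Theorem~\ref{thm:eth}.}
Every use of Cauchy--Schwarz squares the advantage, and here we use it only once. The coordinates are now the neighbourhoods of $O(\log n)$ single vertices. We choose these vertices so that no clique affected by the resampling contains two of them. Each coordinate then contributes the number of $(k-2)$-cliques of a \emph{fixed} graph that lie in a variable set of vertices. We show that this function is mildly hard for almost every fixed graph, and finish with Levin's proof of the XOR lemma~\cite{Lev}.

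\section{Preliminaries}

Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\poly(\cdot)$ may depend on $k$. Time is measured on a word RAM with $O(\log(nQ))$-bit words that can draw a uniform integer from a given range in one step. We assume that $c$ is a rational number that fits in a word.

We use the Efron--Stein decomposition~\cite[Chapter~8]{OD}. Let $(\Omega,\mu)$ be a finite probability space. Every $g:\Omega^t\to\mathbb C$ can be written as $g=\sum_{S\subseteq[t]}g_S$, where $g_S$ depends only on the coordinates in $S$ and has mean zero in each of them. Moreover, $\sum_S\|g_S\|_2^2=\|g\|_2^2$. If $W,W'\sim\mu^t$ are equal on the coordinates in $J$ and otherwise independent, then
\begin{equation}\label{eq:es}
\E\big[g_S(W)\overline{g_{S'}(W')}\big]=
\begin{cases}\|g_S\|_2^2&\text{if }S=S'\subseteq J,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The clique form}

Let $\slots$ be the family of $s$-subsets of $[k]$. We call its members \emph{slots}, and put $D=|\slots|$. The size parameter $m\ge 1$ will be chosen later.

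\begin{definition}
An \emph{array} is a tuple $x=(x_e)_{e\in\slots}$ of tensors $x_e:[m]^e\to\F_p$. The \emph{clique form} is
\[
T(x)=\sum_{v\in[m]^k}\ \prod_{e\in\slots}x_e(v_e),\qquad\text{where }v_e=(v_i)_{i\in e}.
\]
\end{definition}

The form $T$ is linear in each slot, and it captures the worst-case problem.

\begin{claim}\label{clm:cut}
Let $h=\lceil n/m\rceil$. Given $G^*$, one can write down arrays $x^a$ for $a\in[h]^k$, each in time $O(m^s)$, such that $\sum_aT(x^a)\equiv\Cl(G^*)\pmod p$.
\end{claim}

\begin{proof}
Set $x^a_e(v_e)=1$ if the numbers $(a_i-1)m+v_i$, $i\in e$, increase strictly with $i$ and form an edge of $G^*$. Otherwise set it to $0$. Any two elements of $[k]$ share a slot. Hence $\sum_aT(x^a)$ counts the increasing $k$-tuples that form a clique.
\end{proof}

The arrays that arise from random hypergraphs have a particular form. Let $\chain\subseteq\slots$ consist of the $d=k-s+1$ intervals $e_i=\{i,\dots,i+s-1\}$.

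\begin{definition}
A \emph{seed} is a tuple $w=(w^0_e,w^1_e)_{e\in\slots}$ of tensors $[m]^e\to\{0,1\}$, with $w^1_e=0$ for $e\notin\chain$. Let $\Omega$ be the set of seeds. Let $\mu$ be the distribution on $\Omega$ in which all unconstrained entries are independent $\mathrm{Bernoulli}(c)$ bits. The \emph{value} of a seed is
\[
\tau(w)=T\big((w^0_e-w^1_e)_{e\in\slots}\big)\in\F_p .
\]
\end{definition}

\section{Construction of block oracles}

The goal of this section is to turn a weak predictor into the following object, with noticeable probability.

\begin{definition}
A function $\Or:\Omega\to\F_p$ is a \emph{$\delta$-oracle} if $\Pr_{w\sim\mu}[\Or(w)\ne\tau(w)]\le\delta$.
\end{definition}

Given $\eps,\delta\in(0,1)$, we fix
\begin{equation}\label{eq:params}
\gamma=\frac{\eps^{2^d}}2,\qquad
\ell=\Big\lceil\log_{3/2}\frac{16p^2}{\delta\gamma^2}\Big\rceil,\qquad
t=\ell2^\ell,\qquad m=\Big\lfloor\frac n{kt}\Big\rfloor .
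\end{equation}
Throughout this section we assume $n\ge kt$.

\subsection{Restricting to a sum over blocks}

Identify $[t]\times[k]\times[m]$ with a subset of $[n]$. The vertex $(j,i,v)$ has \emph{block} $j$ and \emph{colour} $i$, and the leftover vertices have neither. An $s$-set is \emph{internal of type $e$} if it equals $\{(j,i,v_i):i\in e\}$ for some $j\in[t]$ and $v\in[m]^e$. A \emph{background} $z$ specifies which non-internal $s$-sets are edges. In a random background, each is an edge independently with probability $c$.

Take a background $z$, seeds $W=(W_1,\dots,W_t)\in\Omega^t$, and $b\in\{0,1\}^\chain$. Put $b_e=0$ for $e\notin\chain$. Let $G_b(z,W)$ be the hypergraph that extends $z$ and contains $\{(j,i,v_i):i\in e\}$ exactly when $(W_j)^{b_e}_e(v)=1$. For random $z$ and $W\sim\mu^t$, each $G_b(z,W)$ is distributed as $\ER(n,c)$. Define
\[
F_z(W)=\sum_{b\in\{0,1\}^\chain}(-1)^{|b|}f(G_b(z,W)).
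\]

\begin{lemma}\label{lem:restrict}
Suppose that $f$ has advantage $\eps$. Then there is a primitive $p$-th root of unity $\omega$ such that, with probability at least $\gamma$ over $z$,
\begin{equation}\label{eq:corr}
\Big|\E_{W\sim\mu^t}\omega^{F_z(W)-\sum_j\tau(W_j)}\Big|\ge\gamma .
\end{equation}
\end{lemma}

The proof relies on an identity, which we verify afterwards.

\begin{claim}\label{clm:cancel}
For all $z$ and $W$, we have $\sum_b(-1)^{|b|}\Cl(G_b(z,W))\equiv\sum_{j=1}^t\tau(W_j)\pmod p$.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:restrict}]
The probability that $f\equiv\Cl$ is the average of $\E\omega^{f-\Cl}$ over all $p$-th roots of unity $\omega$. The root $1$ contributes $1/p$ to this average. So some $\omega\ne1$ satisfies $|\E\omega^{f-\Cl}|\ge\eps$.

For $i\in[d]$, let $y_i^0$ collect the tensors $(W_j)^0_{e_i}$ over all $j$, and define $y_i^1$ likewise. Let $g_0=\omega^{f(G_0)-\Cl(G_0)}$, viewed as a function of $(z,W)$. Recursively, let $g_i=g_{i-1}\overline{g'_{i-1}}$, where $g'_{i-1}$ is $g_{i-1}$ with $y^0_i$ replaced by $y^1_i$.

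The function $g_{i-1}$ does not involve $y^1_i$. Conditioned on all variables other than $y_i^0$ and $y_i^1$, the values $g_{i-1}$ and $g'_{i-1}$ are therefore independent and identically distributed. It follows that
\[
\E g_i=\E\big|\E_{y^0_i}g_{i-1}\big|^2\ge|\E g_{i-1}|^2 ,
\]
and so $\E g_d\ge\eps^{2^d}=2\gamma$. By Claim~\ref{clm:cancel}, $g_d=\omega^{F_z(W)-\sum_j\tau(W_j)}$. Thus the left side of~\eqref{eq:corr} has mean at least $2\gamma$ over $z$. As it never exceeds $1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:cancel}]
Consider the contribution of one $k$-set $K$. Suppose that for some $e\in\chain$ it contains no internal set of type $e$. Then whether $K$ is a clique does not depend on $b_e$, and its contribution cancels.

Otherwise $K$ contains all $k$ colours, so it has exactly one vertex of each. Its vertices of colours $i$ and $i+1$ lie in a common internal set, because some $e\in\chain$ contains both $i$ and $i+1$. Hence all of $K$ lies in one block, say $K=\{(j,i,v_i):i\in[k]\}$. Writing $w=W_j$, the contribution of $K$ is
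\[
\prod_{e\in\chain}\big(w^0_e(v_e)-w^1_e(v_e)\big)\prod_{e\notin\chain}w^0_e(v_e).
\]
Summing over $v\in[m]^k$ gives $\tau(W_j)$.
\end{proof}

\subsection{Isolating one block}

Fix $\omega$ and $z$. The next operator plays the part that the H{\aa}stad-type operator plays in~\cite{DMN}.

\begin{definition}\label{def:operator}
Make the following independent random choices:
\begin{itemize}
\item a uniform block $j_0\in[t]$ and a uniform map $\varphi:[t]\to[\ell]$;
\item two tuples $Y^0,Y^1\sim\mu^t$;
\item a uniform $\theta\in\F_p^\ell$ and a uniform $4p$-th root of unity $\sigma$.
\end{itemize}
For $u\in\{0,1\}^\ell$ and $w\in\Omega$, let $W(u,w)\in\Omega^t$ have $w$ in position $j_0$ and $Y_j^{u_{\varphi(j)}}$ in every other position $j$. Set
\[
\Psi(w)=2^{-\ell}\sum_{u\in\{0,1\}^\ell}\omega^{F_z(W(u,w))-\theta\cdot u}.
\]
Let $\Or(w)$ be an element $a\in\F_p$ for which $\omega^a$ is closest to $\bar\sigma\Psi(w)$, with ties broken by a fixed rule.
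\end{definition}

\begin{lemma}\label{lem:isolate}
If~\eqref{eq:corr} holds, then $\Or$ is a $\delta$-oracle with probability at least $10^{-\ell}$.
\end{lemma}

\begin{proof}
Let $g(W)=\omega^{F_z(W)-\sum_j\tau(W_j)}$, and write $R=(j_0,\varphi,Y^0,Y^1)$. The values of the seeds in $W(u,w)$ add up to $\tau(w)+a_0+\sum_ia_iu_i$, where
\[
a_0=\sum_{j\ne j_0}\tau(Y_j^0),\qquad
a_i=\sum_{j\ne j_0:\ \varphi(j)=i}\big(\tau(Y^1_j)-\tau(Y^0_j)\big).
\]
Put $\xi_i=a_i-\theta_i$ for $i\in[\ell]$. The vector $\xi$ is uniform and independent of $R$, and
\begin{equation}\label{eq:factor}
\Psi(w)=\omega^{\tau(w)+a_0}\,\Gamma(w),\qquad\text{where }\ 
\Gamma(w)=\E_u\big[\omega^{\xi\cdot u}g(W(u,w))\big].
\end{equation}
We will show that $\Gamma$ has a fair chance of being nearly constant. Let $\Gamma_0=\E_w\Gamma(w)$ and $V=\E_w|\Gamma(w)-\Gamma_0|^2$.

Exactly $2\lfloor p/6\rfloor+1\ge p/5$ of the $p$-th roots of unity have real part at least $1/2$. So with probability at least $5^{-\ell}$, every $\omega^{\xi_i}$ is such a root. Fix any $\xi$ with this property.

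\emph{The mean.} For each $u$, the tuple $W(u,w)$ has distribution $\mu^t$. Therefore $\E_R\Gamma_0=\E[g]\prod_i\frac{1+\omega^{\xi_i}}2$. Each factor of the product has squared modulus at least $3/4$, which gives
\begin{equation}\label{eq:mean}
\E_R|\Gamma_0|^2\ge\kappa:=\gamma^2(3/4)^\ell .
\end{equation}

\emph{The variance.} We have $\Gamma(w)-\Gamma_0=\E_u\big[\omega^{\xi\cdot u}\sum_{S\ni j_0}g_S(W(u,w))\big]$. Expand the square using independent $u$ and $u'$. Given $j_0,\varphi,u,u'$, the tuples $W(u,w)$ and $W(u',w)$ are equal on
\[
J=\{j_0\}\cup\{j:u_{\varphi(j)}=u'_{\varphi(j)}\}
\]
and independent elsewhere. By~\eqref{eq:es} and the triangle inequality,
\[
\E_RV\le\sum_S\|g_S\|_2^2\,\Pr[j_0\in S\subseteq J].
\]
The event $u=u'$ has probability $2^{-\ell}$. For fixed $u\ne u'$ and $|S|=r\ge1$, the probability that $j_0\in S\subseteq J$ is at most
\[
\frac rt\Big(1-\frac1\ell\Big)^{r-1}\le\frac1t\sum_{i=0}^{r-1}\Big(1-\frac1\ell\Big)^i\le\frac\ell t=2^{-\ell}.
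\]
Since $\|g\|_2=1$, we conclude that $\E_RV\le2^{1-\ell}$.

\emph{Rounding.} Our choice of $\ell$ gives $(4p^2/\delta)2^{1-\ell}\le\kappa/2$. By~\eqref{eq:mean}, the random variable $|\Gamma_0|^2-(4p^2/\delta)V$ has mean at least $\kappa/2$. It is at most $1$, so it is at least $\kappa/4$ with probability at least $\kappa/4$. When this happens, $\Gamma_0\ne0$, and Chebyshev's inequality yields
\[
\Pr_w\Big[|\Gamma(w)-\Gamma_0|>\frac{|\Gamma_0|}{2p}\Big]\le\delta .
\]
For every other $w$, the angle between $\Gamma(w)$ and $\Gamma_0$ is at most $\arcsin\frac1{2p}\le\frac\pi{4p}$.

With probability at least $1/(4p)$, the angle between $\sigma$ and $\omega^{a_0}\Gamma_0$ is also at most $\pi/(4p)$. By~\eqref{eq:factor}, $\bar\sigma\Psi(w)$ is then within angle $\pi/(2p)$ of $\omega^{\tau(w)}$. Distinct $p$-th roots of unity are at least $2\pi/p$ apart in angle, so $\Or(w)=\tau(w)$.

Altogether, the probability of success is at least
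\[
5^{-\ell}\cdot\frac\kappa4\cdot\frac1{4p}=\frac{\gamma^2}{16p}\Big(\frac3{20}\Big)^\ell\ge10^{-\ell},
\]
where we used $\gamma^2/(16p)\ge(2/3)^\ell$.
\end{proof}

In the successful case of this proof, $|\Psi(w)|\ge\sqrt\kappa/4$, and the rounding has an angular margin of $\pi/(2p)$. Hence $O(\ell)$ bits of precision suffice to evaluate $\Or$. Algorithm~\ref{alg:oracle} combines the two lemmas.

\begin{algorithm}[H]
\KwIn{$f$ (predictor), $n$, $p$, $c$, $\eps$ (advantage), $\delta$ (accuracy)}
\KwOut{a procedure $\Or:\Omega\to\F_p$}
Set $\gamma,\ell,t,m$ by~\eqref{eq:params}\;
Draw a uniform primitive $p$-th root of unity $\omega$ and a random background $z$\;
Draw $j_0,\varphi,Y^0,Y^1,\theta,\sigma$ as in Definition~\ref{def:operator}\;
\Return{the function $\Or$ determined by these choices}
\caption{\textsf{Construct-block-oracle}}\label{alg:oracle}
\end{algorithm}

\begin{lemma}\label{lem:oracle}
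The algorithm \textsf{Construct-block-oracle} runs in time $2^{O(\ell)}n^s$, and its output $\Or$ satisfies the following.
\begin{enumerate}
\item One evaluation of $\Or$ takes $2^{\ell+d}$ non-adaptive queries to $f$ and time $2^{O(\ell)}n^s$.
\item If $f$ has advantage $\eps$, then $\Or$ is a $\delta$-oracle with probability at least $15^{-\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Computing $\Psi(w)$ requires $2^\ell$ values of $F_z$. Each requires $2^d$ queries, and a query can be written down in time $O(n^s)$. Since $p,t\le2^{O(\ell)}$, the time bounds follow. By Lemmas~\ref{lem:restrict} and~\ref{lem:isolate}, the success probability is at least $(\gamma/p)10^{-\ell}$, and $\gamma/p\ge(2/3)^\ell$.
\end{proof}

\section{Description of \textsf{Count-from-predictor}}

Two further routines are needed for Theorem~\ref{thm:main}. The first extends a block oracle to all arrays. Let $M=\lceil p/\bar c\rceil$.

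\begin{lemma}\label{lem:split}
For every $\Or:\Omega\to\F_p$ there is a randomized procedure $B_\Or$ on arrays that makes $M^D$ non-adaptive calls to $\Or$ and uses $O(M^Dm^s)$ further time. If $\Or$ is a $\delta$-oracle, then $\Pr[B_\Or(x)\ne T(x)]\le M^D\delta$ for every array $x$.
\end{lemma}

\begin{proof}
We first show how to \emph{split} a residue $a\in\F_p$ into $M$ random bits whose sum is $a$ modulo $p$, so that each bit by itself is $\mathrm{Bernoulli}(c)$. Let $L$ be the largest integer with $L\le cM$ and $L\equiv a\pmod p$. Since $p\le cM\le M-p$, we have $0\le L$ and $L+p\le M$. Choose the number of ones to be $L+p$ with probability $(cM-L)/p$, and $L$ otherwise. Its mean is $cM$. Then place the ones in uniformly random positions.

Given $x$, treat every slot $e$ and position $v\in[m]^e$ independently, as follows. If $e\in\chain$, draw independent $\mathrm{Bernoulli}(c)$ bits $w^1_{e,l}(v)$ for $l\in[M]$. If $e\notin\chain$, set these bits to zero. Then split $x_e(v)+\sum_lw^1_{e,l}(v)$ into bits $w^0_{e,l}(v)$, $l\in[M]$.

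By construction, $x_e=\sum_l(w^0_{e,l}-w^1_{e,l})$. Multilinearity gives
\[
T(x)=\sum_{\mathbf l\in[M]^\slots}\tau(w^{\mathbf l}),\qquad\text{where }\ w^{\mathbf l}=\big(w^0_{e,l_e},w^1_{e,l_e}\big)_{e\in\slots}.
\]
Each bit $w^0_{e,l}(v)$ is $\mathrm{Bernoulli}(c)$ even after conditioning on all the bits $w^1$. Hence every $w^{\mathbf l}$ has distribution exactly $\mu$. Define $B_\Or(x)=\sum_{\mathbf l}\Or(w^{\mathbf l})$ and apply a union bound.
\end{proof}

The second routine protects us against failed constructions, as the dictatorship test does in~\cite{DMN}. It is described and analysed in Appendix~\ref{app:check}.

\begin{lemma}\label{lem:check}
There are a constant $\rho=\rho(k)\in(0,1)$ and an algorithm \textsf{Checked-evaluation} with the following properties. It receives an array $x$, a number $\beta\in(0,1/2)$, and access to a randomized procedure $B$ from arrays to $\F_p$ that uses fresh coins on each call.
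\begin{enumerate}
\item For every $B$, it outputs $T(x)$ or $\bot$ with probability at least $1-\beta$.
\item If $\Pr[B(y)\ne T(y)]\le\rho$ for every array $y$, it outputs $T(x)$ with probability at least $1-\beta$.
\item It makes $O(\log(1/\beta))$ non-adaptive calls to $B$ and uses $O(m^s\log(1/\beta))$ further time.
\end{enumerate}
\end{lemma}

\begin{algorithm}[H]
\KwIn{$G^*$ (hypergraph on $[n]$), $f$ (predictor), $p$, $c$, $\eps$}
\KwOut{an element of $\F_p$, or $\bot$}
\tcp{Parameters}
Set $\delta=\rho/M^D$, and set $\gamma,\ell,t,m$ by~\eqref{eq:params}\;
\lIf{$n<kt$}{\Return{$\Cl(G^*)\bmod p$, found by exhaustive search}}
Form the arrays $x^a$, $a\in[h]^k$, of Claim~\ref{clm:cut}\;
Set $N=5\cdot15^\ell$ and $\beta=1/(100Nh^k)$\;
\tcp{Build candidate oracles and use each under supervision}
\For{$i=1$ \KwTo $N$}{
  Obtain $\Or_i$ from \textsf{Construct-block-oracle}\;
  For each $a\in[h]^k$, let $v_{i,a}$ be the output of \textsf{Checked-evaluation} on $x^a$, $\beta$ and $B_{\Or_i}$\;
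}
\lIf{some $i$ has $v_{i,a}\ne\bot$ for all $a$}{\Return{$\sum_av_{i,a}$ for the first such $i$}}
\Return{$\bot$}
\caption{\textsf{Count-from-predictor}}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound the cost. We have $M\le2p/\bar c$ and $1/\delta=O(M^D)$. By~\eqref{eq:params}, $2^\ell$ is polynomial in $p/(\eps\bar c)$, and hence so are $t$ and $N$. If $n<kt$, exhaustive search takes time $O(t^k)$. Otherwise $m\ge1$ and $n<(m+1)kt\le2mkt$, so $h\le2kt$. The number of queries is then
\[
N\cdot h^k\cdot O(\log(1/\beta))\cdot M^D\cdot2^{\ell+d}=\poly\big(p/(\eps\bar c)\big).
\]
Lemmas~\ref{lem:oracle}, \ref{lem:split} and~\ref{lem:check} likewise bound the time by $n^s\cdot\poly(p/(\eps\bar c))$. No query depends on the answer to another.

We turn to correctness. By Item~1 of Lemma~\ref{lem:check} and a union bound, with probability at least $99/100$ every $v_{i,a}$ is $T(x^a)$ or $\bot$. In that case, Claim~\ref{clm:cut} shows that the output is correct or $\bot$. This proves Item~2 of the theorem.

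Now suppose that $f$ has advantage $\eps$. By Lemma~\ref{lem:oracle}, some $\Or_i$ is a $\delta$-oracle, except with probability $e^{-5}<1/100$. For the first such $i$, Lemma~\ref{lem:split} shows that $B_{\Or_i}$ errs with probability at most $\rho$ on every array. By Item~2 of Lemma~\ref{lem:check}, no $v_{i,a}$ for this $i$ is $\bot$, except with probability $1/100$. The output is therefore correct with probability at least $97/100$.
\end{proof}

\section{Optimal exponents against circuits}

This section proves Theorem~\ref{thm:eth}. We work with graphs and with $c=1/2$, and we reuse letters from earlier sections. Write $\ee(x)=\exp(2\pi ix)$. With $\lambda$ as in non-uniform ETH, set
\[
\beta=\min\Big(\frac\lambda{200},\frac1{32}\Big),\qquad\alpha=\frac\beta2,\qquad k_0=\max\Big(4,\frac{30}\lambda\Big).
\]
Fix $k\ge k_0$, and let $r=k-2\ge k/2$. We also use
\[
\eps=n^{-\beta k},\qquad S=n^{\lambda k/30},\qquad m=\lfloor\sqrt n\rfloor,\qquad
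\kappa=\frac{18^{-r}}5,\qquad\eta=\frac{2^{-r^2}\kappa}5 .
\]
Fix a real number $\theta$ with $\eps\le|\theta|\le1/2$. We take $n$ to be large in terms of $k$ and $\lambda$ only. A \emph{disc circuit} is a Boolean circuit whose output encodes a complex number of modulus at most $1$, with $\lceil\log_2n\rceil$ bits of precision.

\subsection{Mild hardness on a fixed graph}

Let $U=[r]\times[m]$, where the vertex $(i,v)$ has colour $i$. For a graph $J$ on $U$ and $y\in\{0,1\}^U$, let $h_J(y)$ be the number of $r$-cliques of $J$ inside the set $\{v:y_v=1\}$.

\begin{definition}
The graph $J$ is \emph{easy} if there are a disc circuit $C$ of size at most $S$ and a real polynomial $L$ of degree less than $r$ such that
\[
\E_y\big|C(y)-\ee\big(\theta h_J(y)+L(y)\big)\big|\le\eta
\]
for uniform $y\in\{0,1\}^U$. Otherwise $J$ is \emph{hard}.
\end{definition}

\begin{lemma}\label{lem:mild}
Under non-uniform ETH, at least a $2^{-r^2}$ fraction of the graphs on $U$ are hard.
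\end{lemma}

We need to know that the frequency $\theta$ can detect a suitable number of randomly signed cliques.

\begin{claim}\label{clm:chaos}
There is an integer $1\le K\le n^{1/8}$ with the following property. If $Z$ is a sum of $K^r$ distinct multilinear monomials of degree $r$ in independent uniform signs, with coefficients $\pm1$, then $\E\cos(2\pi\theta Z)\le1-\kappa$.
\end{claim}

\begin{proof}
Let $\nu(K)=4\pi^2\theta^2K^r$. If $\nu(1)>9^{-r}$, take $K=1$. Then $Z=\pm1$, and $1-\cos(2\pi\theta)\ge8\theta^2\ge\nu(1)/5\ge\kappa$.

Otherwise let $K$ be the largest integer with $\nu:=\nu(K)\le9^{-r}$. Then $\nu\ge2^{-r}\nu(K+1)>18^{-r}$, and $K\le\eps^{-2/r}\le n^{4\beta}\le n^{1/8}$. We have $\E Z^2=K^r$, and Bonami's lemma~\cite[Chapter~9]{OD} gives $\E Z^4\le9^r(\E Z^2)^2$. From $1-\cos x\ge x^2/2-x^4/24$ we get
\[
1-\E\cos(2\pi\theta Z)\ge\frac\nu2-\frac{9^r\nu^2}{24}\ge\frac\nu4\ge\kappa .\qedhere
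\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mild}]
Suppose that the fraction of hard graphs is less than $2^{-r^2}$.

\emph{Detecting cliques in subsets of a fixed graph.} Let $H$ be any graph on $U$ whose edges join distinct colours. Let $b$ be a bit vector indexed by the pairs of colours. For a graph $J$ on $U$, form $J^b$ by toggling those edges of $H$ whose colour pair $e$ has $b_e=1$. If $J$ is uniform then so is each $J^b$. By a union bound, we may fix $J$ so that all $J^b$ are easy, with circuits $C_b$ and polynomials $L_b$.

Let $X\subseteq U$ be an input. Draw $y\in\{0,1\}^U$ uniformly. For $a\in\{0,1\}^r$, form $y^a$ by flipping the bits at those vertices of $X$ whose colour $i$ has $a_i=1$. Each $y^a$ is uniform.

An alternating sum over $a$ annihilates every monomial that does not contain a vertex of $X$ of each colour. In particular, it annihilates every $L_b$. A surviving monomial of $h_{J^b}$ has exactly one vertex of each colour, and the alternating sum over $b$ annihilates it unless its vertices form a clique of $H$. Therefore
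\[
Z:=\sum_{a,b}(-1)^{|a|+|b|}h_{J^b}(y^a)=\sum_{P}\pm\prod_{v\in P}(2y_v-1),
\]
where $P$ ranges over the $r$-cliques of $H[X]$ and the signs do not depend on $y$.

Multiply the numbers $C_b(y^a)$, conjugating those for which $|a|+|b|$ is odd. There are at most $2^{r^2}$ factors, each in the unit disc. So the product differs from $\ee(\theta Z)$ by at most $2^{r^2}\eta=\kappa/5$ in expectation. Its expected real part is consequently
\begin{itemize}
\item at least $1-\kappa/5$ if $H[X]$ has no $r$-clique; and
\item at most $1-4\kappa/5$ if $H[X]$ has exactly $K^r$ of them, by Claim~\ref{clm:chaos}.
\end{itemize}
Let $N=r\lfloor(\log_2n)/12\rfloor$. By sampling, a randomized circuit of size $(S+n)\cdot\poly(\log n)$ distinguishes these two cases with error at most $2^{-N^2}$. This circuit depends on $H$ but not on $X$.

\emph{Deciding satisfiability.} Given a 3-CNF formula with $N$ clauses, divide the clauses into $r$ equal groups. Each group involves at most $3N/r$ variables, which have at most $n^{1/4}$ assignments. Let colour $i$ of $H$ contain $K$ copies of each assignment to the variables of group $i$. These fit, since $Kn^{1/4}\le m$, and the unused vertices stay isolated. Join two vertices of different colours when their assignments are consistent.

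Call the set of groups in which a variable occurs its type, and rename the variables in order of type. Then $H$ depends only on the number of variables of each type. There are thus at most $(3N+1)^{2^r}=\poly(\log n)$ possible graphs $H$, and we include a distinguishing circuit for each.

Start with the assignments that satisfy their own group. Call an $r$-tuple of them, one from each group, a \emph{solution} if it is pairwise consistent. Solutions exist exactly when the formula is satisfiable.

We now isolate a solution, in the manner of Valiant and Vazirani~\cite{VV}. For $i=1,\dots,r$ in turn, choose $j$ uniformly from $\{1,\dots,\lceil\log_2m\rceil+1\}$, and keep each assignment of group $i$ with probability $2^{-j}$. Suppose that $u\ge1$ assignments of group $i$ occur in solutions before this step. For the $j$ with $1/4<u2^{-j}\le1/2$, exactly one of them is kept with probability at least $u2^{-j}(1-u2^{-j})\ge1/8$.

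Let $X$ consist of all copies of the kept assignments. If the formula is unsatisfiable, $H[X]$ has no $r$-clique. If it is satisfiable, then with probability $1/\poly(\log n)$ a unique solution remains, and $H[X]$ has exactly $K^r$ cliques of size $r$.

Repeating $\poly(\log n)$ times decides satisfiability with error $2^{-\Omega(N^2)}$. There are $2^{O(N\log N)}$ formulas, so one setting of the coins works for all of them. Since $S\ge n$, the resulting circuit has size $n^{\lambda k/30}\cdot\poly(\log n)$. This is less than $2^{\lambda N}=\Omega(n^{\lambda k/24})$, contradicting non-uniform ETH.
\end{proof}

\subsection{Isolating one coordinate with advice}

Circuits can store solved examples, so no guessing or testing is needed here. The following is Levin's argument~\cite{Lev}, written for complex phases. Let $\delta=\eta^2/32$.

\begin{lemma}\label{lem:xor}
Let $y_1,\dots,y_t$ be independent uniform bit strings. Let $\Phi(y_1,\dots,y_t)$ and $\phi_1(y_1),\dots,\phi_t(y_t)$ take values on the unit circle, and suppose that
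\[
\Big|\E\Big[\Phi\prod_i\overline{\phi_i}\Big]\Big|>\rho:=(1-\delta)^t .
\]
Then there are an index $i$ and a function $\psi=\sum_{l=1}^{l_0}c_l\Phi_l$ with $\E|\psi-\phi_i|\le\eta/2$. Here $l_0=\lceil16/(\eta\rho)^2\rceil$, the coefficients satisfy $\sum_l|c_l|\le1/\rho$, and each $\Phi_l$ is obtained from $\Phi$ by fixing all arguments other than $y_i$.
\end{lemma}

\begin{proof}
Let $\rho_i$ be the maximum over $y_1,\dots,y_i$ of $\big|\E_{y_{>i}}[\Phi\prod_{j>i}\overline{\phi_j}]\big|$. Then $\rho<\rho_0\le\rho_1\le\dots\le\rho_t=1$, so some $i$ has $\rho_{i-1}>(1-\delta)\rho_i$. Fix $y_1,\dots,y_{i-1}$ attaining $\rho_{i-1}$, and set
\[
\psi_0(y_i)=\frac\zeta{\rho_i}\E_{y_{>i}}\Big[\Phi\prod_{j>i}\overline{\phi_j}\Big],
\]
where the unit complex number $\zeta$ makes $\E[\psi_0\overline{\phi_i}]=\rho_{i-1}/\rho_i$. Since $|\psi_0|\le1$, we get $\E|\psi_0-\phi_i|^2\le2\delta=(\eta/4)^2$.

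Now replace the expectation over $y_{>i}$ by an average over $l_0$ independent samples. The mean squared error is at most $1/(\rho^2l_0)\le(\eta/4)^2$. Fixing the best samples gives $\psi$.
\end{proof}

\subsection{Completing the argument}

\begin{lemma}\label{lem:phase}
Assume non-uniform ETH. If $f$ is a circuit of size $n^{\alpha k}$ with outputs in $\{0,\dots,n^k-1\}$, then $\big|\E_{G\sim\ER(n,1/2)}\ee\big(\theta(f(G)-\Cl(G))\big)\big|\le\eps$.
\end{lemma}

\begin{proof}
Let $g(G)=\ee(\theta(f(G)-\Cl(G)))$, and suppose that $|\E g|>\eps$. Let $t=O(\log n)$ be the least integer with $\rho:=(1-\delta)^t\le\eps^2/4$. Note that $\rho\ge\eps^2/8$.

\emph{Choosing the coordinates.} Let $R$ be a large constant, depending on $k$. Partition $[n]$ into vertices $b_1,\dots,b_R$, sets $A_1,\dots,A_R$ of size $\lfloor n/(4R)\rfloor$, and a remaining set $V$ of size at least $n/2$.

Let $I_j$ be the lexicographically first independent subset of $A_j$ that has size $u=\lfloor\frac12\log_2n\rfloor$ and has no edge to any $b_{j'}$ with $j'\ne j$. If no such set exists, let $I_j=\emptyset$. Put $I=\bigcup_jI_j$. These choices do not examine any pair $\{b_j,a\}$ with $a\in A_j$.

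Form $G'$ from $G$ by resampling the pairs $\{b_j,a\}$ with $a\in I_j$, for all $j$. Conditioned on the other pairs, $G$ and $G'$ are independent and identically distributed. Hence
\begin{equation}\label{eq:cs}
\E\big[g(G)\overline{g(G')}\big]\ge|\E g|^2>\eps^2 .
\end{equation}
Call $a\in I_j$ \emph{active} if the pair $\{b_j,a\}$ differs between $G$ and $G'$. Consider three events.
\begin{enumerate}
\item \emph{Every $I_j$ has size $u$.} Cut $A_j$ into $u$ nearly equal pieces and greedily pick one vertex from each. Each vertex of the next piece is eligible independently with probability at least $2^{-R}n^{-1/2}$. So this event fails with probability $\exp(-\Omega(\sqrt n/\log n))$.

\item \emph{At least $t$ vertices are active.} Given the first event, the number of active vertices is binomial with parameters $Ru$ and $1/2$. For large $R$, a Chernoff bound makes the failure probability at most $\eps^2/4$.

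\item \emph{For each $j$, some set $U_j\subseteq V$ of $rm$ neighbours of $b_j$ induces a hard graph.} Here $U_j$ is identified with $U$ in increasing order. Except with probability $\exp(-\Omega(n))$, the neighbours of $b_j$ in $V$ contain $\Omega(\sqrt n)$ disjoint sets of size $rm$. These induce independent uniform graphs. By Lemma~\ref{lem:mild}, the event fails with probability $\exp(-\Omega(\sqrt n))$.
\end{enumerate}
All three hold except with probability at most $\eps^2/2$. Neither these events nor the set of active vertices depends on the edges between $\bigcup_jA_j$ and $V$.

Let $y_1,\dots,y_t\in\{0,1\}^V$ be the neighbourhoods in $V$ of the first $t$ active vertices $a_1,\dots,a_t$. By~\eqref{eq:cs} and averaging, we can fix everything in $(G,G')$ other than $y_1,\dots,y_t$ so that the three events hold and
\begin{equation}\label{eq:fixed}
\Big|\E_{y_1,\dots,y_t}\big[g(G)\overline{g(G')}\big]\Big|\ge\eps^2/2>\rho .
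\end{equation}
The strings $y_i$ remain independent and uniform.

\emph{The difference of the counts is a sum.} A $k$-set that is a clique in just one of $G$ and $G'$ contains a pair $\{b_j,a\}$ with $a\in I_j$ active. It contains no other $b_{j'}$, since $a$ is not adjacent to $b_{j'}$. It also contains no other vertex of $I$, since $I_j$ is independent and $b_j$ has no neighbour in $I\setminus I_j$. Therefore
\[
\Cl(G)-\Cl(G')=\text{constant}+\sum_{i=1}^t\sigma_ih_i(y_i),
\]
where the signs $\sigma_i\in\{\pm1\}$ are fixed. Here, if $a_i\in I_j$, then $h_i(y_i)$ is the number of $r$-cliques in the common neighbourhood of $a_i$ and $b_j$.

\emph{The contradiction.} By~\eqref{eq:fixed}, Lemma~\ref{lem:xor} applies to $\Phi=\ee(\theta(f(G)-f(G')))$ and $\phi_i=\ee(\sigma_i\theta h_i)$. It yields an index $i$ and a function $\psi$ that combines $O(\eps^{-4})$ evaluations of $f$. Projecting $\psi$ onto the unit disc does not increase its distance from $\phi_i$. Compute this projection to within $\eta/2$, and conjugate if $\sigma_i=-1$. We obtain a disc circuit $C$ with $\E|C-\ee(\theta h_i)|\le\eta$, whose size is
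\[
O(\eps^{-4})\cdot\big(n^{\alpha k}+\poly(\log n)\big)\le n^{5\beta k}\le S .
\]
Say $a_i\in I_j$, and let $J=G[U_j]$. By averaging, fix the bits of $y_i$ outside $U_j$ without increasing the error. Cliques that are not contained in $U_j$ now contribute monomials of degree less than $r$. So $h_i$ becomes $h_J$ plus a polynomial of degree less than $r$. This makes $J$ easy, contrary to the third event.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
We have
\[
\Pr[f\equiv\Cl\!\!\pmod q]=\frac1q\sum_{-q/2<a\le q/2}\E\ee\Big(\frac aq(f-\Cl)\Big).
\]
At most $1+2\eps q$ values of $a$ have $|a/q|<\eps$. For each of the others, Lemma~\ref{lem:phase} with $\theta=a/q$ bounds the modulus of the expectation by $\eps$. The total is at most $1/q+3\eps\le1/q+n^{-\alpha k}$.
\end{proof}

\appendix
\section{Description of the algorithm \textsf{Checked-evaluation}}\label{app:check}

A \emph{random pure tensor} in slot $e$ is $x_e(v)=\prod_{i\in e}r_{e,i}(v_i)$, where the vectors $r_{e,i}\in\F_p^m$ are independent and uniform. If every slot is pure, then
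\begin{equation}\label{eq:pure}
T(x)=\prod_{i=1}^k\ \sum_{v=1}^m\ \prod_{e\ni i}r_{e,i}(v),
\end{equation}
which can be computed in time $O(m)$.

Number the slots $1,\dots,D$. Let $\mathcal H_j$ be the distribution on arrays in which the first $j$ slots are uniform and the rest are random pure tensors, all independently. One \emph{round} of testing $B$ consists of the following checks, and it fails if any of them fails.
\begin{itemize}
\item Draw $x\sim\mathcal H_0$ and check that $B(x)=T(x)$, using~\eqref{eq:pure}.
\item For each $j\in[D]$, draw the slots other than $j$ from $\mathcal H_j$, and write $B[y]$ for the result of calling $B$ with $y$ in slot $j$. Draw uniform tensors $y,y'$ and a random pure tensor $z$. Using five calls, check that
\[
B[y+z]=B[y]+B[z]\qquad\text{and}\qquad B[y+y']=B[y]+B[y'].
\]
\end{itemize}
Let $\rho_0=2^{-(s+2)D}/4$.

\begin{algorithm}[H]
\KwIn{$x$ (array), $\beta$ (confidence parameter), $B$ (randomized procedure)}
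\KwOut{an element of $\F_p$, or $\bot$}
Set $N=\lceil 8\rho_0^{-2}\ln(2/\beta)\rceil$, and run $N$ independent rounds of testing\;
\For{$i=1$ \KwTo $N$}{
  For each slot $e$, draw $y^0_e$ uniformly and set $y^1_e=x_e-y^0_e$\;
  Set $v_i=\sum_{b\in\{0,1\}^\slots}B\big((y_e^{b_e})_{e\in\slots}\big)$\;
}
\lIf{more than $\rho_0N/2$ rounds failed}{\Return{$\bot$}}
\Return{a most frequent value among $v_1,\dots,v_N$}
\caption{\textsf{Checked-evaluation}}
\end{algorithm}

\begin{claim}\label{clm:sound}
If a round fails with probability $\nu$, then $\Pr_{x\sim\mathcal H_D}[B(x)\ne T(x)]\le2^{(s+1)D}\nu$.
\end{claim}

\begin{proof}
Let $\Delta=B-T$ and $\eta_j=\Pr_{x\sim\mathcal H_j}[\Delta(x)\ne0]$. The first check gives $\eta_0\le\nu$.

Fix $j\ge1$. Since $T$ is linear in slot $j$, the two checks for this slot are the same for $\Delta$ as for $B$. The array with $z$ in slot $j$ has distribution $\mathcal H_{j-1}$, so
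\begin{equation}\label{eq:step}
\Pr\big[\Delta[y+z]\ne\Delta[y]\big]\le\nu+\eta_{j-1}.
\end{equation}

We next compare a pure step with a uniform step. A nontrivial character $\chi$ of the space of tensors is given by a nonzero tensor. Averaging over the last factor of $z$ shows that $\E_z\chi(z)$ is the probability that contracting this tensor with the other $s-1$ factors gives zero. Each contraction keeps a nonzero tensor nonzero with probability at least $1/2$. Thus $0\le\E_z\chi(z)\le1-2^{1-s}$.

Condition on the slots other than $j$. Let $u_a(y)=\Pr[\Delta[y]=a]$, where the probability is over the coins of $B$, and let $P=\sum_a(\E u_a)^2$. The tensors $y$ and $y+y'$ are independent, so $P=\Pr[\Delta[y+y']=\Delta[y]]$. By Parseval's identity and the bound $\sum_a\|u_a\|_2^2\le1$,
\[
\Pr\big[\Delta[y+z]=\Delta[y]\big]=\sum_a\sum_\chi|\widehat{u_a}(\chi)|^2\,\E_z\chi(z)\le P+(1-2^{1-s})(1-P).
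\]
Equivalently, $1-P\le2^{s-1}\Pr[\Delta[y+z]\ne\Delta[y]]$. Averaging over the other slots and using~\eqref{eq:step} gives
\[
\Pr\big[\Delta[y+y']\ne\Delta[y]\big]\le2^{s-1}(\nu+\eta_{j-1}).
\]
If $\Delta[y+y']=\Delta[y]$ and the second check passes, then $\Delta[y']=0$. Hence $\eta_j\le\nu+2^{s-1}(\nu+\eta_{j-1})$. By induction, $\eta_j\le2^{(s+1)j}\nu$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:check}]
Item~3 can be read off from the algorithm. Let $\nu$ be the probability that a round fails.

If $\nu>\rho_0$, then by Hoeffding's inequality the output is $\bot$ except with probability $\beta/2$. Suppose instead that $\nu\le\rho_0$. Each array $(y_e^{b_e})_e$ is uniform, and the values of $T$ on these $2^D$ arrays add up to $T(x)$. By Claim~\ref{clm:sound}, each $v_i$ is wrong with probability at most $2^D2^{(s+1)D}\rho_0=1/4$. So the most frequent value is $T(x)$ except with probability $\beta/2$. This proves Item~1.

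For Item~2, take $\rho=\rho_0/(24D)$. A round makes at most $6D$ calls, so $\nu\le\rho_0/4$. By Hoeffding's inequality, the algorithm outputs $\bot$ with probability at most $\exp(-2N(\rho_0/4)^2)\le\beta/2$. Together with the previous paragraph, this shows that it outputs $T(x)$ with probability at least $1-\beta$.
\end{proof}

\end{document}
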